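\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{The Bochner technique for Betti numbers of K\"ahler manifolds with bisectional curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether Gromov's Betti number theorem holds for K\"ahler manifolds when sectional curvature is replaced by holomorphic bisectional curvature, with no assumption on the volume. We prove that it does, over $\R$, in complex dimension three, with the optimal bound $2^6$ for almost nonnegative curvature. In dimension four we bound all even Betti numbers, and hence the total Betti number in terms of the Euler characteristic. In every dimension $n$ we bound $h^{n-1,1}$. These results come from two pointwise inequalities: nonnegative bisectional curvature makes the Weitzenb\"ock operator nonnegative on $(n-1,1)$-forms and, if $n=4$, on $(2,2)$-forms.
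\end{abstract}

\textbf{Keywords:} Bisectional curvature, Weitzenb\"ock operator, Hodge numbers, collapse

\textbf{MSC (2020):} 53C55, 53C20, 32Q10

\section{Introduction}

A central theme of comparison geometry is that lower curvature bounds limit the amount of topology a manifold can carry. By Gromov's theorem \cite{Gr81}, the Betti numbers of a closed Riemannian manifold are bounded in terms of its dimension, its diameter and a lower bound for its sectional curvature. The volume plays no role, so the theorem also applies to collapsing sequences. A lower bound for the Ricci curvature does not give the same conclusion \cite{ShYa89}.

On a K\"ahler manifold the natural condition between these two is a lower bound for the holomorphic bisectional curvature. Compact manifolds on which this curvature is positive or nonnegative have been classified \cite{Mo79,SiYa80,Mok88}, and a comparison theory for arbitrary lower bounds is developed in \cite{Liu15,Lo20,LeTa19}. We ask whether Gromov's theorem belongs to this theory. If the volume is also bounded from below, the K\"ahler-Ricci flow of \cite{LeTa19} produces a metric of bounded curvature and the answer is positive. Without a volume bound, the answer is to our knowledge only available in complex dimensions one and two.

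In those dimensions it comes from the Bochner technique. By estimates of Gallot \cite{Ga81} and Li \cite{Li80}, a Hodge number $h^{p,q}$ is bounded as soon as nonnegative bisectional curvature forces the Weitzenb\"ock operator to be nonnegative on $(p,q)$-forms. This is classical for $(p,0)$-forms \cite{Bo46} and for $(1,1)$-forms \cite{BiGo65,GoKo67}. For other primitive forms, the known results impose conditions on the eigenvalues of the K\"ahler curvature operator \cite{PeWi21} or of the Calabi curvature operator \cite{BNPSW25}. This includes the recent work on $(n-1,1)$-forms \cite{Wi26,Imp26}. Such conditions do not follow from a sign on the bisectional curvature.

Our setting is as follows. Let $M$ be a compact connected K\"ahler manifold of complex dimension $n$. We write $M\in\mathcal K(n,\kappa,D)$, with $\kappa\ge0$, if the diameter of $M$ is at most $D$ and $R(u,\bar u,v,\bar v)\ge-\kappa|u|^2|v|^2$ for all vectors $u,v$ of type $(1,0)$.

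Our main result (Theorem \ref{main}) is that nonnegative bisectional curvature makes the Weitzenb\"ock operator nonnegative on $(n-1,1)$-forms for every $n$, on all forms for $n=3$, and on all forms of even degree for $n=4$. It follows that there are nondecreasing functions $F_n$, with $F_n(t)\to1$ as $t\to0$, such that every $M\in\mathcal K(n,\kappa,D)$ satisfies
\begin{align}
h^{n-1,1}(M)&\le n^2\,F_n(\kappa D^2)&&\text{for every } n\ge2,\label{i1}\\
\textstyle\sum_j b_j(M;\R)&\le 2^6\,F_3(\kappa D^2)&&\text{for } n=3,\label{i2}\\
\textstyle\sum_j b_j(M;\R)&\le 2^8\,F_4(\kappa D^2)-\chi(M)&&\text{for } n=4.\label{i3}
\end{align}
Flat tori show that the constants $n^2$, $2^6$ and $2^8$ are optimal.

Inequality (\ref{i2}) settles the question for threefolds. Inequality (\ref{i3}) settles it for fourfolds with $\chi\ge0$, and we deduce from it the case of fourfolds with pseudoeffective canonical class. We do not settle the question in all dimensions. The first Hodge number that we cannot bound unconditionally is $h^{2,1}$ of a fourfold.

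Section 2 recalls the Bochner technique. Section 3 expresses bisectional curvature through symmetric tensors of rank two and derives the inequalities we shall use. Section 4 contains the proof of the main result and two examples. Section 5 deduces the topological bounds, and Section 6 discusses what remains open. The facts about Pauli matrices needed in dimension four are proved in the Appendix.

\section{Background on the Bochner technique}\label{background}

Let $V$ be a Hermitian vector space with a unitary basis $e_1,\dots,e_n$. In the applications, $V$ is the space of $(1,0)$-vectors at a point of $M$.

\begin{defi}
A \emph{K\"ahler curvature tensor} on $V$ is a tensor $R_{i\bar jk\bar l}$ that is symmetric in $i,k$ and in $j,l$, and satisfies $\overline{R_{i\bar jk\bar l}}=R_{j\bar il\bar k}$. It has \emph{nonnegative bisectional curvature} if $R(u,\bar u,v,\bar v)\ge0$ for all $u,v\in V$.
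\end{defi}

The curvature of a manifold is normalized so that $R_{1\bar11\bar1}$ is the Gauss curvature when $n=1$. Then $\Ric_{i\bar j}=\sum_kR_{i\bar jk\bar k}$ has the same eigenvalues as the Riemannian Ricci tensor, and its trace $s$ is half the scalar curvature. We set
$$B_{jk}=R_{j\bar jk\bar k}=R_{j\bar kk\bar j}.$$

Let $E_{ij}$ be the elementary matrix that sends $e_j$ to $e_i$. Every unitary representation of $U(n)$ induces a complex linear representation $\rho$ of the Lie algebra $\End(V)$, with $\rho(X^*)=\rho(X)^*$.

\begin{defi}
The \emph{Weitzenb\"ock operator} of $R$ in this representation is
\begin{equation}\label{W}
W=W(R)=\sum_{i,j,k,l}R_{i\bar jk\bar l}\,\rho(E_{ji})\rho(E_{lk}).
\end{equation}
\end{defi}

The operator $W$ is self-adjoint, linear in $R$, and independent of the unitary basis. It commutes with equivariant maps. On the complexification of a real representation it is a real operator, so its nonnegativity can be tested on real vectors. On $V$ itself, $W$ is the Ricci endomorphism.

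The space of $(p,q)$-forms is the representation $\Lambda^{p,q}=\Lambda^pV^*\otimes\Lambda^qV$. On a K\"ahler manifold the Weitzenb\"ock formula reads
$$dd^*+d^*d=\nabla^*\nabla+W$$
(see, e.g., \cite[Chap.~9]{Pe16} and \cite{PeWi21}). The kernel of such an operator is controlled by the following result of Gallot and Li \cite{Ga81,Li80}, for which we also refer to \cite{Be88} and \cite[Chap.~9]{Pe16}.

\begin{thm}\label{gallot}
For every $N$ and $c>0$ there is a nondecreasing function $F:[0,\infty)\to[1,\infty)$, with $F(t)\to1$ as $t\to0$, that has the following property. Consider a closed connected Riemannian $N$-manifold with $\Ric\ge-c\kappa$ and diameter at most $D$. Consider on it a Hermitian bundle of rank $r$, a unitary connection $\nabla$, and a self-adjoint endomorphism $W\ge-c\kappa$. Then
$$\dim\ker(\nabla^*\nabla+W)\le r\,F(\kappa D^2).$$
\end{thm}

\begin{defi}
A bidegree $(p,q)$ is \emph{admissible} in dimension $n$ if $W(R)\ge0$ on $\Lambda^{p,q}$ for every $R$ with nonnegative bisectional curvature.
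\end{defi}

Complex conjugation and the Hodge star commute with $W$. Hence, if $(p,q)$ is admissible, so are $(q,p)$ and $(n-p,n-q)$. We recall the two classical cases with their proofs.

\begin{prop}[\cite{Bo46,BiGo65,GoKo67}]\label{classical}
The bidegrees $(p,0)$ and $(1,1)$ are admissible in every dimension.
\end{prop}

\begin{proof}
On $\Lambda^{0,p}=\Lambda^pV$, the terms of (\ref{W}) in which the two matrices act on different factors cancel, because $R$ is symmetric in $i,k$. What remains is the action of $\Ric\ge0$ as a derivation.

For $\Lambda^{1,1}=\End(V)$ it suffices to consider a Hermitian matrix $\eta$, which we may take to be diagonal with entries $\lambda_j$. The matrices $[E_{jk},\eta]=(\lambda_k-\lambda_j)E_{jk}$ are mutually orthogonal. Therefore $\langle W\eta,\eta\rangle=\sum_{j,k}B_{jk}(\lambda_j-\lambda_k)^2\ge0$.
\end{proof}

\section{Bisectional curvature and symmetric tensors of rank two}\label{ranktwo}

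In this section we regard $R$ as a Hermitian form on symmetric matrices and describe the inequalities that bisectional curvature imposes on it.

We identify a matrix $T$ with the tensor $\sum T_{ik}\,e_i\otimes e_k$, so that $X\otimes X$ acts by $T\mapsto XTX^t$. The operator
$$\widehat R=\sum R_{i\bar jk\bar l}\,E_{ji}\otimes E_{lk}$$
on $V\otimes V$ is self-adjoint and vanishes on $\Lambda^2V$. Up to normalization, its restriction to $\Sym^2V$ is the \emph{Calabi curvature operator}, and the quadratic form $X\mapsto\tr(\widehat R\,(X\otimes X))$ on Hermitian matrices defines the \emph{K\"ahler curvature operator}. For $T\in\Sym^2V$ we write
$$R(T)=\langle\widehat RT,T\rangle=\sum R_{i\bar jk\bar l}\,T_{ik}\overline{T_{jl}}.$$
Every Hermitian form on $\Sym^2V$ arises in this way from a unique K\"ahler curvature tensor. Finally, we put $u\odot v=\frac12(u\otimes v+v\otimes u)$ and $u^2=u\otimes u$.

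\begin{lem}\label{rank}
The tensor $R$ has nonnegative bisectional curvature if and only if $R(T)\ge0$ for every symmetric matrix $T$ of rank at most two.
\end{lem}

\begin{proof}
We have $R(u\odot v)=R(u,\bar u,v,\bar v)$. Over $\C$, a quadratic form is a product of two linear forms exactly when its rank is at most two.
\end{proof}

\subsection{Two useful inequalities}

The tensors that will occur in Section \ref{weitz} have higher rank, and $R$ may be negative on them. The next two lemmas limit how negative it can be. In both, $R$ is assumed to have nonnegative bisectional curvature.

\begin{lem}\label{cut}
Let $h=\sum_jh_je_j^2$ with $h_j\ge0$. For every $(\sigma_1,\dots,\sigma_n)\in[-1,1]^n$,
$$R(h)+2\sum_{j<k}B_{jk}\,h_jh_k\,(1+\sigma_j\sigma_k)\ge0.$$
\end{lem}

\begin{proof}
The left-hand side is affine in each $\sigma_j$, so we may assume that $\sigma_j=\pm1$ for all $j$. Given signs $\delta_1,\dots,\delta_n$, let
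$$a=\sum_{\sigma_j=1}\delta_j\sqrt{h_j}\,e_j,\qquad b=\sum_{\sigma_j=-1}\delta_j\sqrt{h_j}\,e_j.$$
The tensor
$$a^2+b^2=h+2\sum_{j<k,\ \sigma_j=\sigma_k}\delta_j\delta_k\sqrt{h_jh_k}\;e_j\odot e_k$$
has rank at most two, so $R(a^2+b^2)\ge0$ by Lemma \ref{rank}. We average over all choices of the $\delta_j$. The functions $1$ and $\delta_j\delta_k$, $j<k$, are orthonormal, and $R(e_j\odot e_k)=B_{jk}$. Hence
$$R(h)+4\sum_{j<k,\ \sigma_j=\sigma_k}B_{jk}h_jh_k\ge0,$$
which is the claim.
\end{proof}

The second lemma concerns $V=\C^2\otimes\C^2$. We denote by $T_1,\dots,T_{10}$ the symmetric Pauli matrices (see the Appendix). They form an orthogonal basis of $\Sym^2V$, with $|T_\alpha|^2=4$.

\begin{lem}\label{half}
Let $w_1,\dots,w_{10}$ be nonnegative numbers, none of which exceeds the sum of the other nine. Then $\sum_\alpha w_\alpha R(T_\alpha)\ge0$.
\end{lem}

\begin{proof}
For $\alpha\ne\beta$ there is a complex number $\zeta$ of modulus one such that $P=\zeta T_\alpha T_\beta$ is a Pauli matrix different from $I$. Its eigenvalues are $1,1,-1,-1$. So the symmetric matrices $T_\alpha\pm\zeta T_\beta=T_\alpha(I\pm P)$ have rank two. Adding the two inequalities given by Lemma \ref{rank}, we get
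$$R(T_\alpha)+R(T_\beta)\ge0.$$
If no $R(T_\alpha)$ is negative, there is nothing to prove. Otherwise $R(T_\alpha)=-m<0$ for some $\alpha$, and $R(T_\beta)\ge m$ for all $\beta\ne\alpha$. The sum in the statement is then at least $m\big(\sum_{\beta\ne\alpha}w_\beta-w_\alpha\big)\ge0$.
\end{proof}

\section{The Weitzenb\"ock operator in nonnegative bisectional curvature}\label{weitz}

In this section we find two new admissible bidegrees. In each case we begin, like Bishop and Goldberg \cite{BiGo65}, by choosing a basis adapted to the form. The resulting expression is no longer a sum of bisectional curvatures, and its sign is determined by the lemmas of Section \ref{ranktwo}.

\subsection{Forms of type $(n-1,1)$}

Let $n\ge2$. Since $\Lambda^{n-1}V^*\cong V\otimes\det^{-1}$, we have
\begin{equation}\label{split}
\Lambda^{n-1,1}\cong(V\otimes V)\otimes{\det}^{-1}\cong\big(\Sym^2V\otimes{\det}^{-1}\big)\oplus\Lambda^{n-2,0}.
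\end{equation}
We regard the elements of the first summand as symmetric matrices, on which
$$\rho(X)=X\otimes I+I\otimes X-\tr X.$$

\begin{lem}\label{formula1}
Let $h=\sum_jh_je_j^2$, where the $h_j$ are real and $\sum_jh_j^2=1$. For every K\"ahler curvature tensor $R$,
\begin{equation}\label{f1}
\langle Wh,h\rangle=\sum_{j<k}R\big(h_ke_j^2+h_je_k^2\big)+R(h)+2\sum_{j<k}B_{jk}\big(1-h_j^2-h_k^2\big).
\end{equation}
\end{lem}

\begin{proof}
We expand (\ref{W}) and put $L=\Ric\otimes I+I\otimes\Ric$. The terms in which both matrices act on the same factor give $L$, and those in which they act on different factors give $2\widehat R$. The terms with one trace give $-2L$, and the term with two traces gives $s$. Thus $W=s-L+2\widehat R$, and
$$\langle Wh,h\rangle=s-2\sum_j\Ric_{j\bar j}\,h_j^2+2R(h).$$
Since $\Ric_{j\bar j}=\sum_kB_{jk}$, this equals
\begin{equation}\label{mid}
\sum_jB_{jj}(1-2h_j^2)+2R(h)+2\sum_{j<k}B_{jk}\big(1-h_j^2-h_k^2\big).
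\end{equation}
On the other hand, $R(h)=\sum_{j,k}R_{j\bar kj\bar k}h_jh_k$, and therefore
\begin{align*}
\sum_{j<k}R\big(h_ke_j^2+h_je_k^2\big)&=\sum_jB_{jj}(1-h_j^2)+\sum_{j\ne k}R_{j\bar kj\bar k}h_jh_k\\
&=\sum_jB_{jj}(1-2h_j^2)+R(h).
\end{align*}
Substituting this in (\ref{mid}) gives (\ref{f1}).
\end{proof}

\begin{prop}\label{n11}
The bidegree $(n-1,1)$ is admissible in every dimension $n\ge2$.
\end{prop}

\begin{proof}
By (\ref{split}) and Proposition \ref{classical}, it is enough to prove $\langle Wh,h\rangle\ge0$ for a symmetric matrix $h$ of norm one. By the Takagi factorization \cite[Sect.~4.4]{HoJo13}, there is a unitary basis in which $h=\sum_jh_je_j^2$ with $h_1\ge h_2\ge\dots\ge h_n\ge0$.

The first sum in (\ref{f1}) is nonnegative by Lemma \ref{rank}. We now treat the other two terms. Since $B_{jk}\ge0$, Lemma \ref{cut} shows that it suffices to find $\sigma\in[-1,1]^n$ such that
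\begin{equation}\label{need}
h_jh_k(1+\sigma_j\sigma_k)\le\sum_{l\ne j,k}h_l^2\qquad\text{for all } j<k.
\end{equation}
Let $x=h_2/h_1\in[0,1]$, and choose
$$\sigma_1=1,\qquad\sigma_2=-1,\qquad\sigma_k=-(1-x)\quad\text{for } k\ge3.$$
There are three cases.
\begin{enumerate}
\item If $(j,k)=(1,2)$, the left-hand side of (\ref{need}) is zero.
\item If $j=1$ and $k\ge3$, it equals $h_1h_kx=h_2h_k\le h_2^2$, and $h_2^2$ occurs on the right.
\item If $2\le j<k$, then $\sigma_j\sigma_k\le1-x$. The left-hand side is at most $h_2^2(2-x)=h_1^2x^2(2-x)\le h_1^2$, and $h_1^2$ occurs on the right.
\end{enumerate}
Hence (\ref{need}) holds.
\end{proof}

\subsection{Forms of type $(2,2)$ in dimension four}

Now let $n=4$, so that $\Lambda^{2,2}=\End(\Lambda^2V)$. Here $\rho(X)\varphi=[D_X,\varphi]$, where
$$D_X\Gamma=X\Gamma+\Gamma X^t$$
for every antisymmetric matrix $\Gamma$. A unitary basis identifies $V$ with $\C^2\otimes\C^2$. The six antisymmetric Pauli matrices $\Gamma_1,\dots,\Gamma_6$ then form an orthogonal basis of $\Lambda^2V$.

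We use the notation of Lemma \ref{pauli}. The fifteen Pauli matrices other than $I$ are labelled $X_{ab}$, $a<b$. To each $T_\alpha$ corresponds a vector $\epsilon^\alpha\in\{\pm1\}^6$ whose entries have sum zero.

\begin{lem}\label{formula2}
Let $\varphi\in\End(\Lambda^2V)$ satisfy $\varphi\Gamma_a=\lambda_a\Gamma_a$, with $\lambda_a\in\R$. For every K\"ahler curvature tensor $R$,
$$\langle W\varphi,\varphi\rangle=\frac18\sum_{\alpha=1}^{10}x_\alpha^2\,R(T_\alpha),\qquad\text{where } x_\alpha=\sum_{a=1}^6\epsilon^\alpha_a\lambda_a.$$
\end{lem}

\begin{proof}
Write $\widehat R=\sum c_{XY}\,X\otimes Y$, where $X$ and $Y$ range over the Pauli matrices and $c_{XY}=\frac1{16}\tr(\widehat R\,(X\otimes Y))$. These matrices are Hermitian, so
$$\langle W\varphi,\varphi\rangle=\sum_{X,Y}c_{XY}\,\big\langle[D_Y,\varphi],[D_X,\varphi]\big\rangle.$$
Clearly $[D_I,\varphi]=0$. Let $X=X_{ab}$. Since $X^2=I$, we have $D_X\Gamma=X(\Gamma+X\Gamma X^t)$. By Lemma \ref{pauli}(i), $D_X$ annihilates $\Gamma_c$ for $c\ne a,b$, and it exchanges the lines spanned by $\Gamma_a$ and $\Gamma_b$, doubling lengths.

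Hence the matrix of $[D_X,\varphi]$ vanishes outside the positions $(a,b)$ and $(b,a)$, where its entries have modulus $2|\lambda_a-\lambda_b|$. These fifteen commutators are mutually orthogonal, and so
$$\langle W\varphi,\varphi\rangle=\frac12\sum_{a<b}\tr\big(\widehat R\,(X_{ab}\otimes X_{ab})\big)\,(\lambda_a-\lambda_b)^2.$$
As $\widehat R$ vanishes on $\Lambda^2V$, the trace can be computed in the orthonormal basis $T_\alpha/2$ of $\Sym^2V$. By Lemma \ref{pauli}(ii) it equals $-\frac14\sum_\alpha\epsilon^\alpha_a\epsilon^\alpha_b\,R(T_\alpha)$. Finally,
$$-\sum_{a<b}\epsilon^\alpha_a\epsilon^\alpha_b(\lambda_a-\lambda_b)^2=\Big(\sum_a\epsilon^\alpha_a\lambda_a\Big)^2-\Big(\sum_a\epsilon^\alpha_a\Big)\Big(\sum_a\epsilon^\alpha_a\lambda_a^2\Big)=x_\alpha^2,$$
and the formula follows.
\end{proof}

\begin{prop}\label{p22}
The bidegree $(2,2)$ is admissible in dimension four.
\end{prop}

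\begin{proof}
We first reduce to the forms of Lemma \ref{formula2}. The representation $\Lambda^2V$ of $SU(4)$ is the complexification of a Euclidean space $U$ of dimension six, and $SU(4)\to SO(U)$ is the usual double covering. Thus $\End(\Lambda^2V)$ is the complexification of $\mathfrak{so}(U)\oplus\Sym^2U$. The center of $U(4)$ acts trivially on it.

The summand $\mathfrak{so}(U)\cong\mathfrak{su}(4)$ occurs in $\Lambda^{1,1}$ and is covered by Proposition \ref{classical}. So we may assume that $\varphi$ is a real symmetric endomorphism of $U$. Since $W$ annihilates the identity, we may also assume that $\tr\varphi=0$.

The Pauli matrices belong to $SU(4)$. By Lemma \ref{pauli}(i), the lines $\C\Gamma_a$ are their joint eigenspaces in $\Lambda^2V$, with real eigenvalues. These lines are therefore spanned by an orthonormal basis of $U$. Some element of $SO(U)$ diagonalizes $\varphi$ in this basis. Hence, after a change of the unitary basis of $V$, we have $\varphi\Gamma_a=\lambda_a\Gamma_a$ with $\sum_a\lambda_a=0$.

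We now check that the weights $w_\alpha=x_\alpha^2$ satisfy the hypothesis of Lemma \ref{half}. By Lemma \ref{pauli}(iii), the vectors $\epsilon^\alpha$ represent the ten partitions of six indices into two triples. Two given indices lie in the same triple for four of these partitions and in different triples for six. So $\sum_\alpha\epsilon^\alpha_a\epsilon^\alpha_b=-2$ for $a\ne b$, and
$$\sum_\alpha x_\alpha^2=10\sum_a\lambda_a^2-2\sum_{a\ne b}\lambda_a\lambda_b=12\sum_a\lambda_a^2.$$
By the Cauchy-Schwarz inequality, $x_\alpha^2\le6\sum_a\lambda_a^2$ for each $\alpha$. Thus no weight exceeds half of the total, and Lemmas \ref{half} and \ref{formula2} give $\langle W\varphi,\varphi\rangle\ge0$.
\end{proof}

We can now state the main result.

\begin{thm}\label{main}
Let $R$ be a K\"ahler curvature tensor in dimension $n\ge2$ with nonnegative bisectional curvature. Then $W(R)\ge0$
\begin{enumerate}
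\item on $\Lambda^{n-1,1}$ and $\Lambda^{1,n-1}$, for every $n$;
\item on all forms, if $n=3$;
\item on all forms of even degree, if $n=4$.
\end{enumerate}
\end{thm}

\begin{proof}
The first claim follows from Proposition \ref{n11}. Up to conjugation and the Hodge star, the bidegrees in dimension three are $(p,0)$, $(1,1)$ and $(2,1)$. Those of even total degree in dimension four are $(p,0)$ with $p$ even, $(1,1)$, $(3,1)$ and $(2,2)$. All of them are admissible by Propositions \ref{classical}, \ref{n11} and \ref{p22}.
\end{proof}

\begin{rem}
The Riemannian analogue fails already for $2$-forms (cf.\ \cite{LMP26}). Take the Fubini-Study tensor with sectional curvature in $[1,4]$, in complex dimension at least two, and subtract the tensor of constant curvature $1$. The difference has nonnegative sectional curvature, but its Weitzenb\"ock operator is negative on the K\"ahler form.
\end{rem}

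\subsection{Examples}

Our first example shows that the estimate in dimension four leaves no room. Let
$$R(T)=|T|^2-\tfrac12|\tr T|^2$$
on $\Sym^2\C^4$. Up to scale, this is the curvature tensor of the complex quadric. It has nonnegative bisectional curvature, because $|\tr T|^2\le2|T|^2$ when $T$ has rank at most two. If $T_1=I$, then $R(T_1)=-4$ and $R(T_\alpha)=4$ for $\alpha\ne1$. For $\lambda=\epsilon^1$ we have $x_1^2=36$ and $\sum_\alpha x_\alpha^2=72$. The negative term in Lemma \ref{formula2} then cancels the positive ones exactly.

Our second example, in the spirit of Choi's biquadratic form \cite{Ch75}, shows that Theorem \ref{main} cannot be obtained by splitting $R$ into tensors with nonnegative curvature operators. Choose $\zeta\in\C$ with $|\zeta|=1$ and $|\zeta-1|=\frac12$. For $T\in\Sym^2\C^3$ with diagonal entries $t_1,t_2,t_3$, let
$$R(T)=Q(t)+2\sum_{j<k}|T_{jk}|^2,\qquad Q(t)=\sum_j|t_j|^2+2\,\mathrm{Re}\big(t_1\bar t_2+t_2\bar t_3+\zeta t_1\bar t_3\big).$$

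Let us check that $R$ has nonnegative bisectional curvature. Multiplying the $t_j$ by constants of modulus one, we can make any two of the three mixed coefficients of $Q$ equal to $1$, while the third becomes $\zeta$ or $\bar\zeta$. Comparison with $|t_1+t_2+t_3|^2$ gives $Q(t)\ge-m$, where $m=\min_{j<k}|t_jt_k|$. This is enough if $m=0$.

Suppose that $m>0$ and that $T$ is singular. The matrix with entries $T_{jk}/\sqrt{|t_jt_k|}$ is singular, and its diagonal part is unitary. Its off-diagonal part therefore has Hilbert-Schmidt norm at least one. Hence $2\sum_{j<k}|T_{jk}|^2\ge m$, and $R(T)\ge0$.

Now suppose that $R=R'+R''$, where $R'$ has nonnegative Calabi curvature operator and $R''$ has nonnegative K\"ahler curvature operator. Both summands have nonnegative bisectional curvature. The form $R$ vanishes on the rank two tensors
$$e_1^2-e_2^2,\qquad e_2^2-e_3^2,\qquad e_1^2-\zeta e_3^2.$$
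These tensors thus lie in the kernel of $R'$, and they span the diagonal matrices. So $|R''_{1\bar21\bar2}|=1$, whereas $R''_{1\bar12\bar2}\le R_{1\bar12\bar2}=\frac12$. But testing the K\"ahler curvature operator of $R''$ on the matrices $zE_{12}+\bar zE_{21}$ gives $|R''_{1\bar21\bar2}|\le R''_{1\bar12\bar2}$, a contradiction.

In particular, both curvature operators of $R$ have a negative eigenvalue. If $R$ is extended by zero to $\C^n$, $n\ge5$, its Calabi curvature operator has at most five positive eigenvalues and its K\"ahler curvature operator has at most eight. The first is then not $\frac n2$-nonnegative and the second is not $(n-1)^2$-nonnegative. So the criteria of \cite{BNPSW25} and \cite{Imp26} do not apply to this tensor.

\section{Bounds for Hodge and Betti numbers}

In this section we pass from the pointwise inequalities to the topology of compact K\"ahler manifolds.

\begin{thm}\label{hodge}
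For every $n$ there is a nondecreasing function $F_n$, with $F_n(t)\to1$ as $t\to0$, such that
$$h^{p,q}(M)\le\binom np\binom nq\,F_n(\kappa D^2)$$
for every $M\in\mathcal K(n,\kappa,D)$ and every admissible bidegree $(p,q)$. In particular, (\ref{i1}), (\ref{i2}) and (\ref{i3}) hold, and the even Betti numbers of a fourfold have sum at most $2^7F_4(\kappa D^2)$.
\end{thm}

\begin{proof}
Let $R^0_{i\bar jk\bar l}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$. Then $R^0(u,\bar u,v,\bar v)\ge|u|^2|v|^2$, so $R+\kappa R^0$ has nonnegative bisectional curvature at every point of $M$. Choose $c=c(n)\ge n$ such that $W(R^0)\le c$ on all forms. In an admissible bidegree,
$$W(R)=W(R+\kappa R^0)-\kappa W(R^0)\ge-c\kappa.$$
Moreover, $\Ric\ge-n\kappa\ge-c\kappa$. The first claim follows from the Hodge theorem and Theorem \ref{gallot}, applied to the bundle of $(p,q)$-forms.

By Theorem \ref{main}, this gives (\ref{i1}). Summing over all bidegrees for $n=3$ gives (\ref{i2}). For $n=4$, summing over $p+q$ even gives $\sum_jb_{2j}\le2^7F_4(\kappa D^2)$. Then (\ref{i3}) follows from $\sum_jb_j=2\sum_jb_{2j}-\chi$.
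\end{proof}

Since Hodge numbers are integers, the bounds become sharp when the curvature is almost nonnegative.

\begin{cor}
For every $n$ there is $\varepsilon>0$ such that, if $M\in\mathcal K(n,\kappa,D)$ and $\kappa D^2\le\varepsilon$, then $h^{p,q}(M)\le\binom np\binom nq$ in all admissible bidegrees. In particular, for $n=3$ no Hodge number of $M$ exceeds that of a torus, and $\sum_jb_j(M;\R)\le2^6$.
\end{cor}

\begin{proof}
Choose $\varepsilon$ so that $F_n(\varepsilon)<1+4^{-n}$ and apply Theorem \ref{hodge}.
\end{proof}

We end the section with a condition that removes the Euler characteristic from (\ref{i3}). The Chern number estimate in the proof is a twisted version of the one for nef bundles in \cite{DPS94}.

\begin{cor}
For every $D$ and $s_0$ there is a constant $C(D,s_0)$ such that $\sum_jb_j(M;\R)\le C(D,s_0)$ whenever $M\in\mathcal K(4,1,D)$ and the mean value $\bar s$ of $s$ is at most $s_0$. In particular, the total Betti number is bounded in terms of $D$ alone if the canonical class of $M$ is pseudoeffective.
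\end{cor}

\begin{proof}
Let $\omega$ be the K\"ahler form and $\mathrm{ric}$ the Ricci form. Then $\beta=\mathrm{ric}+5\omega$ is a K\"ahler form with $\beta\ge\omega$. For a unit vector $v$, let $\Theta_v$ be the real $(1,1)$-form associated with $R(\cdot,\cdot,v,\bar v)$. We have $\Theta_v\ge-\omega$, and the sum of these forms over a unitary basis is $\mathrm{ric}$. Hence $-\beta\le\Theta_v\le\beta$.

By polarization, the entries of the curvature matrix in a unitary frame have $\beta$-norm bounded by an absolute constant. The Chern-Gauss-Bonnet formula then gives $|\chi(M)|\le C_0\int_M\beta^4$, with $C_0$ absolute. By the Khovanskii-Teissier inequality for K\"ahler classes \cite[Sect.~5]{De93},
$$\int_M\beta^4\le\left(\frac{\int_M\beta\wedge\omega^3}{\int_M\omega^4}\right)^4\int_M\omega^4=\Big(5+\frac{\bar s}4\Big)^4\int_M\omega^4.$$
Here $-16\le\bar s\le s_0$, and the last integral is bounded in terms of $D$ by Bishop's volume comparison. So $|\chi(M)|$ is bounded, and (\ref{i3}) applies.

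If the canonical class is pseudoeffective, then $\int_M\mathrm{ric}\wedge\omega^3\le0$, and we can take $s_0=0$.
\end{proof}

\section{Discussion}

We have shown that bisectional curvature controls the Weitzenb\"ock operator beyond the classical bidegrees $(p,0)$ and $(1,1)$. The argument is pointwise, so it is insensitive to collapse. It gives Gromov's theorem with real coefficients for all K\"ahler threefolds, and in even degrees for all K\"ahler fourfolds.

Both new cases rely on a normal form for the differential form, namely the Takagi factorization and the diagonalization provided by $SU(4)\to SO(6)$. No comparable normal form is available for $(2,1)$-forms in dimension four, and we do not know whether that bidegree is admissible. We know of no bidegree, in any dimension, that fails to be admissible. If all of them are, Theorem \ref{hodge} answers the question of the Introduction in full, with the optimal constant $2^{2n}$ for almost nonnegative curvature.

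\appendix
\section{Appendix}

\textbf{Pauli matrices in dimension four.} Let
$$\tau_0=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\tau_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\tau_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad\tau_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
By a \emph{Pauli matrix} we mean one of the sixteen matrices $\tau_\mu\otimes\tau_\nu$. They are Hermitian, have square $I$ and determinant $1$, and form an orthogonal basis of the $4\times4$ matrices. All of them except $I$ are traceless. The product of two distinct ones is a unimodular multiple of a Pauli matrix other than $I$. Any two of them satisfy $PP'=c(P,P')P'P$, with $c(P,P')=\pm1$.

Since $\sum_\mu\tau_\mu\otimes\tau_\mu$ is twice the flip of $\C^2\otimes\C^2$, for every $4\times4$ matrix $T$ we have
\begin{equation}\label{flip}
\sum_XXTX^t=4T^t,
\end{equation}
where $X$ ranges over the Pauli matrices.

Ten Pauli matrices, $T_1,\dots,T_{10}$, are symmetric. The other six, $\Gamma_1,\dots,\Gamma_6$, are antisymmetric. They form two triples,
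$$\tau_2\otimes\tau_0,\ \ \tau_1\otimes\tau_2,\ \ \tau_3\otimes\tau_2\qquad\text{and}\qquad\tau_0\otimes\tau_2,\ \ \tau_2\otimes\tau_1,\ \ \tau_2\otimes\tau_3.$$
Distinct matrices of the same triple anticommute, and matrices of different triples commute. Setting $\eta_a=1$ on the first triple and $\eta_a=-1$ on the second, we thus have
\begin{equation}\label{comm}
c(\Gamma_a,\Gamma_b)=-\eta_a\eta_b\qquad\text{for } a\ne b.
\end{equation}
For $a<b$, let $X_{ab}$ be the Pauli matrix proportional to $\Gamma_a\Gamma_b$. Finally, put $\epsilon^\alpha_a=\eta_a\,c(\Gamma_a,T_\alpha)$.

\begin{lem}\label{pauli}
With this notation:
\begin{enumerate}
\item[(i)] $X_{ab}\Gamma_cX_{ab}^t$ equals $\Gamma_c$ if $c\in\{a,b\}$ and $-\Gamma_c$ otherwise. In particular, the $X_{ab}$ are the fifteen Pauli matrices other than $I$.
\item[(ii)] $X_{ab}T_\alpha X_{ab}^t=-\epsilon^\alpha_a\epsilon^\alpha_b\,T_\alpha$.
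\item[(iii)] The vectors $\pm\epsilon^1,\dots,\pm\epsilon^{10}$ are the twenty elements of $\{\pm1\}^6$ whose entries have sum zero.
\end{enumerate}
\end{lem}

\begin{proof}
Since $(\Gamma_a\Gamma_b)^t=\Gamma_b\Gamma_a$, relation (\ref{comm}) gives $X_{ab}^t=-\eta_a\eta_bX_{ab}$. Hence, for every Pauli matrix $P$,
$$X_{ab}PX_{ab}^t=-\eta_a\eta_b\,c(\Gamma_a,P)\,c(\Gamma_b,P)\,P.$$
For $P=T_\alpha$ this is (ii). For $P=\Gamma_c$, relation (\ref{comm}) turns it into the formula in (i). That formula shows that the $X_{ab}$ are distinct and different from $I$.

For (iii), we apply (\ref{flip}) to $T_\alpha$ and use (i) and (ii). This gives $1-\sum_{a<b}\epsilon^\alpha_a\epsilon^\alpha_b=4$, and so
$$\Big(\sum_a\epsilon^\alpha_a\Big)^2=6+2\sum_{a<b}\epsilon^\alpha_a\epsilon^\alpha_b=0.$$
If $\epsilon^\alpha=\pm\epsilon^\beta$, then $T_\alpha T_\beta$ commutes with every $X_{ab}$. It is therefore a scalar matrix, and $\alpha=\beta$. So the twenty vectors $\pm\epsilon^\alpha$ are distinct, which proves (iii).
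\end{proof}

\end{document}
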